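\documentclass{article}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\G}{\Gamma}
\newcommand{\bs}{\backslash}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Nonlinearity and covolumes of lattices for hyperbolic and rank one complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
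\maketitle

\begin{abstract}
Let $X$ be a locally finite polyhedral complex and $G$ a closed cocompact group of automorphisms of $X$. We prove that if $X$ is Gromov hyperbolic, then no finitely generated nonuniform lattice in $G$ is linear over any field. The same holds when $X$ is $\CAT(0)$ of rank one and the lattice has a spectral gap, hence whenever such a $G$ has Property~(T). It follows that rank one Lie groups are essentially the only hyperbolic locally compact groups with a finitely generated linear nonuniform lattice, and that an irreducible building carrying a linear nonuniform Kazhdan lattice is affine. We also prove a Kazhdan--Margulis theorem for lattices which are linear in a given dimension, in any totally disconnected Kazhdan group with trivial amenable radical. The main tool is a Margulis lemma which needs no relation between the linear representation and the complex.
\end{abstract}

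\section{Introduction}\label{s:intro}

Let $X$ be a connected, locally finite polyhedral complex, and let $G$ be a closed subgroup of $\Aut(X)$ acting cocompactly. We keep this notation throughout. A group is \emph{linear} if it is isomorphic, as an abstract group, to a subgroup of $\GL_n(\K)$ for some $n$ and some field $\K$. Two basic questions about the lattices in $G$ are:
\begin{enumerate}
\item Which of them are linear?
\item Do the linear ones resemble lattices in algebraic groups, as regards finite generation and covolumes?
\end{enumerate}

In the classical case $G$ is a simple algebraic group over a nonarchimedean local field, $X$ is its Bruhat--Tits building, and every lattice is linear. Nonuniform lattices occur in positive characteristic, and their behaviour depends on the rank. In higher rank they have Kazhdan's Property~(T), so they are finitely generated. In rank one they have finitely many cusps and are never finitely generated (Raghunathan~\cite{Ra}, Lubotzky~\cite{Lu}).

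The study of lattices for other complexes was begun for trees (see~\cite{BL}), and the programme of comparing them with the classical ones is set out by Farb--Hruska--Thomas~\cite{FHT}. Thomas~\cite{Th} showed that many Davis complexes admit a nonuniform lattice which is not finitely generated, and have a nondiscrete set of covolumes. Thomas--Wortman~\cite{TW} proved infinite generation for nonuniform lattices with a strict fundamental domain in a right-angled building. However, infinite generation is not a general consequence of negative curvature. Kac--Moody theory provides nonuniform lattices with Property~(T) for certain hyperbolic buildings (see Section~\ref{ss:KM}).

Earlier results on linearity use either higher rank or a particular construction. Monod~\cite{Mo} and Caprace--Monod~\cite{CM} proved arithmeticity theorems for linear irreducible lattices in products. Bader--Caprace--L\'ecureux~\cite{BCL} proved that uniform lattices for exotic $\tilde A_2$--buildings are not linear. R\'emy~\cite{Re2} showed that certain Kac--Moody groups are not linear, and R\'emy--Ronan~\cite{RR} built nonlinear nonuniform lattices for Fuchsian buildings by mixing characteristics. Bader--Furman--Sauer~\cite{BFS} classified the nonuniform lattice embeddings of a large class of groups, assuming a bound on the orders of finite subgroups. That assumption fails for every nonuniform lattice in our $G$.

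Our Main Theorem applies to arbitrary lattices, and to arbitrary hyperbolic or rank one complexes. We say that a $\CAT(0)$ complex has \emph{rank one} if it contains a contracting geodesic line, for instance the axis of a rank one isometry. A lattice $\G<G$ has a \emph{spectral gap} if the representation of $G$ on $L^2_0(\G\bs G)$, the functions of mean zero, does not have almost invariant vectors.

\begin{maintheorem}
Let $\G$ be a nonuniform lattice in $G$. Assume that either:
\begin{enumerate}
\item\label{i:hyp} $X$ is Gromov hyperbolic and $\G$ is finitely generated; or
\item\label{i:rk1} $X$ is $\CAT(0)$ of rank one, $\G$ has a spectral gap, and either $\G$ is finitely generated or $X$ is one-ended.
\end{enumerate}
Then $\G$ is not linear. In particular, if $X$ is hyperbolic or of rank one and $G$ has Property~(T), then every linear lattice in $G$ is uniform.
\end{maintheorem}

\begin{corollary}\label{c:lc}
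Let $H$ be a hyperbolic locally compact group which contains a finitely generated, linear, nonuniform lattice. Then the quotient of $H$ by some compact normal subgroup is a virtually connected simple Lie group of real rank one.
\end{corollary}

\begin{corollary}\label{c:buildings}
Let $X$ be the Davis complex of a Coxeter system $(W,S)$, or more generally the Davis realisation of a locally finite building of type $(W,S)$. Suppose $G$ contains a finitely generated, linear, nonuniform lattice $\G$. Then $W$ is not word hyperbolic. If $W$ is irreducible and $\G$ has a spectral gap, for instance if $\G$ has Property~(T), then $W$ is affine.
\end{corollary}

For finitely generated groups, the content of these results is in positive characteristic, since in characteristic zero Selberg's Lemma bounds the orders of finite subgroups. Case~\eqref{i:hyp} extends the infinite generation theorem of~\cite{Ra,Lu} to all linear lattices for all hyperbolic complexes. In case~\eqref{i:rk1} we prove more. A linear lattice with a spectral gap has finitely many cusps, each with locally finite stabiliser, as in the classical rank one case (Propositions~\ref{p:thin} and~\ref{p:rank_one}). We do not know whether the spectral gap can be dropped.

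For covolumes, write $\cV_n(G)$ for the set of covolumes of those lattices in $G$ which embed in $\GL_n(\K)$ for some field $\K$. The field may vary with the lattice.

\begin{theorem}\label{t:covolumes}
Suppose $G$ has Property~(T) and has no nontrivial closed amenable normal subgroup. Let $n\geq 1$.
\begin{enumerate}
\item The set $\cV_n(G)$ is bounded away from $0$.
\item If $X$ is hyperbolic or of rank one, then $\cV_n(G)$ has only finitely many elements below any given bound.
\end{enumerate}
\end{theorem}

\noindent The first part has no curvature hypothesis, so by taking $X$ to be a Cayley--Abels graph it applies to every totally disconnected Kazhdan group with trivial amenable radical. Covolume bounds of a different kind, for lattices in products, are due to Caprace--Le Boudec~\cite{CLB}.

The main tool is Theorem~\ref{t:margulis} below, a substitute for the Margulis Lemma. We call a finite group of matrices \emph{robust} if its subgroups of small index all have the same linear span. Every vertex stabiliser has a robust subgroup of bounded index, and robust subgroups which nearly fix the same point generate a finite group. The proof uses the theorem of Larsen--Pink~\cite{LP} on finite linear groups.

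The Main Theorem is then proved as follows. We show that a vertex with very large stabiliser is nearly fixed by a robust subgroup coming from a vertex whose stabiliser has prescribed size. We call this \emph{descent}. In case~\eqref{i:hyp} it holds because the fixed sets of robust subgroups either meet or are far apart, so that chains of them follow geodesics. In case~\eqref{i:rk1} we use the spectral gap to find a suitable contracting path. Descent implies that each component of the thin part of $X$ has locally finite stabiliser, and this is incompatible with finite generation.

Section~\ref{s:background} contains background and Section~\ref{s:margulis} proves the Margulis lemma. The Main Theorem and Corollary~\ref{c:lc} are proved in Section~\ref{s:proof}, and Theorem~\ref{t:covolumes} in Section~\ref{s:covolumes}. Section~\ref{s:examples} gives examples and the proof of Corollary~\ref{c:buildings}.

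\section{Background}\label{s:background}

We fix notation for lattices in Section~\ref{ss:lattices}, and collect the geometric facts we need in Section~\ref{ss:geometry}.

\subsection{Lattices and depth}\label{ss:lattices}

Graphs are allowed as polyhedral complexes. We give $X$ its path metric $d$, which is proper and geodesic, and we fix a vertex $o$. Put $V=G\cdot o$. Unless stated otherwise, a \emph{vertex} is an element of $V$. Let $N(r)$ be the number of vertices at distance at most $r$ from a given one.

Let $\G\leq G$ be discrete. The \emph{depth} of a vertex $v$ is the order $h(v)=|\G_v|$ of its stabiliser. Since the $\G_v$--orbit of $w$ has at most $N(d(v,w))$ points,
\begin{equation}\label{e:depth}
h(v)\leq N(d(v,w))\,h(w).
\end{equation}
By Serre's formula (see~\cite{BL}), for a suitable Haar measure the covolume of $\G$ is $\sum_{v\in\G\bs V}1/h(v)$. Hence a lattice has finitely many orbits of vertices of depth at most $M$, for each $M$, and it is nonuniform if and only if $h$ is unbounded.

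For a lattice $\G$ we write $\mu$ for the $G$--invariant probability measure on $\G\bs G$. If $\G$ has a spectral gap, then there is a compactly supported probability measure $\nu$ on $G$ whose averaging operator on $L^2_0(\G\bs G)$ has norm less than $1$ (see Appendix~G of~\cite{BHV}). If $G$ has Property~(T), or equivalently if $\G$ does, then $\G$ is finitely generated and has a spectral gap.

We will also use that the quotient of a linear group by a finite normal subgroup $F$ is linear. This holds because the quotient by $F$ of its normaliser in $\GL_n$ is an affine algebraic group.

\subsection{Hyperbolic and $\CAT(0)$ complexes}\label{ss:geometry}

Suppose $X$ is hyperbolic or $\CAT(0)$. Let $Y$ be the graph on $V$ in which vertices are adjacent if their distance is at most a fixed large constant. We choose this constant so that $Y$ is connected and quasi-isometric to $X$, and the flag complex of $Y$ is simply connected. Let $\Delta\geq2$ bound the valence of $Y$. The depths of adjacent vertices differ by a factor of at most $\Delta$. Subsets of $V$ are identified with the subgraphs of $Y$ that they span. For $C\subset V$, let $\partial C$ be the set of vertices which are not in $C$ but have a neighbour in $C$.

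\begin{lemma}\label{l:boundary}
Let $C\subset V$ be nonempty and connected, and let $Z$ be a component of $V-C$. Then $Z\cap\partial C$ is nonempty and connected.
\end{lemma}

\begin{proof}
It is nonempty since $Y$ is connected. Suppose $Z\cap\partial C=Z_1\sqcup Z_2$, with both parts nonempty and no edge between them. Every triangle of $Y$ contains an even number of edges joining $C$ to $Z_1$. By simple connectivity, so does every loop. But a loop which goes from $C$ to $Z_1$, then through $Z$ to $Z_2$, and then back into $C$, contains exactly one such edge.
\end{proof}

For a finite group $A$ of isometries, put $d_A(x)=\max_{a\in A}d(x,ax)$. There is a constant $c$ such that every point is within $c$ of a vertex, and such that for all finite $A$:
\begin{itemize}
\item[(C1)] there is a point $z$ with $d_A(z)\leq c$, called a \emph{centre} for $A$;
\item[(C2)] if $d_A(x),d_A(y)\leq a$, then $d_A\leq 3a+c$ on every geodesic from $x$ to $y$.
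\end{itemize}
In the $\CAT(0)$ case, $A$ has a fixed point and $d_A$ is convex. In the hyperbolic case, (C1) is the existence of quasi-centres, and (C2) follows from the slimness of quadrilaterals (see~\cite{BH}).

\begin{lemma}\label{l:chain}
For a hyperbolic geodesic space there are constants $L$ and $L'$ with the following property. Let $\sigma_i=[p_{i-1},p_i]$, for $1\leq i\leq l$, be geodesics with $d(\sigma_i,\sigma_{i+2})>L$ for all $i$. Then every geodesic $[p_0,p_l]$ lies in the $L'$--neighbourhood of $\sigma_1\cup\dots\cup\sigma_l$.
\end{lemma}

\begin{proof}
Choose $\delta$ so that triangles are $\delta$--slim, the four point inequality holds with constant $\delta$, and each Gromov product $(x|y)_p$ is within $\delta$ of $d(p,[x,y])$. We may assume $l\geq3$. Put $a_1=p_0$ and $a_l=p_l$. For $1<i<l$, since $\sigma_i$ is connected we may choose $a_i\in\sigma_i$ at distance more than $L/2$ from both $\sigma_{i-1}$ and $\sigma_{i+1}$. Each $[a_i,a_{i+1}]$ then has length more than $L/2$ and lies within $\delta$ of $\sigma_i\cup\sigma_{i+1}$.

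For $1<i<l$, the products $(p_{i-1}|a_{i-1})_{a_i}$ and $(p_i|a_{i+1})_{a_i}$ are at least $L/2-\delta$, while $(p_{i-1}|p_i)_{a_i}=0$. If $L>6\delta$, two applications of the four point inequality give $(a_{i-1}|a_{i+1})_{a_i}\leq2\delta$. The broken geodesic through $a_1,\dots,a_l$ is therefore an $L/2$--local $(1,4\delta)$--quasi-geodesic. For $L$ large it is a quasi-geodesic with uniform constants (Chapter~3 of~\cite{CDP}), and the Morse Lemma completes the proof.
\end{proof}

Now let $X$ be $\CAT(0)$. For a geodesic line $\alpha:\R\to X$, let $t_\alpha:X\to\R$ be the $1$--Lipschitz function such that $\alpha(t_\alpha(x))$ is the point of $\alpha$ nearest to $x$. The line is \emph{contracting} if the images under $t_\alpha$ of balls disjoint from $\alpha$ have bounded diameter. By Proposition~2.9 of~\cite{ACT} and convexity of the metric, there is then a constant $\kappa>0$ such that:
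\begin{itemize}
\item[(K1)] if $t_\alpha(y)-t_\alpha(x)\geq\kappa$, then $[x,y]$ passes within $\kappa$ of $\alpha(t)$ for all $t\in[t_\alpha(x),t_\alpha(y)]$.
\end{itemize}
This implies:
\begin{itemize}
\item[(K2)] if $t_\alpha(x),t_\alpha(y)\leq a$, then $t_\alpha\leq a+\kappa$ on $[x,y]$.
\end{itemize}
Indeed, if $p\in[x,y]$ and $t_\alpha(p)>a+\kappa$, then $[x,p]$ and $[p,y]$ both meet the closed $\kappa$--ball about $\alpha(a)$. This ball is convex, so it contains $p$, a contradiction.

\section{A Margulis lemma for linear groups}\label{s:margulis}

In this section $X$ is arbitrary, and $\G$ is a discrete subgroup of $G$ which is also a subgroup of $\GL_n(\K)$. We may assume $\K$ is algebraically closed. For $A\leq\G$, write $\K[A]$ for the linear span of $A$ in the algebra of $n\times n$ matrices. It is a subalgebra, of dimension between $1$ and $n^2$.

\begin{definition}\label{d:robust}
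Let $m\geq1$. A finite subgroup $A\leq\G$ is \emph{$m$--robust} if $\K[A']=\K[A]$ for every subgroup $A'\leq A$ of index at most $m$.
\end{definition}

If $A$ and $B$ are $m$--robust subgroups of a finite group, then $\langle A,B\rangle$ is $m$--robust, since a subgroup of index at most $m$ in $\langle A,B\rangle$ meets each of $A$ and $B$ in a subgroup of index at most $m$. Hence each stabiliser $\G_v$ has a largest $m$--robust subgroup, which we denote by $R_m(v)$. We put
\[
\cA_m(v)=\K[R_m(v)],\qquad P_m(v)=\{\gamma\in\G\cap\cA_m(v)\mid \gamma\text{ has finite order}\}.
\]
These objects depend $\G$--equivariantly on $v$.

\begin{theorem}\label{t:margulis}
There is an integer $J$, depending only on $n$ and $X$, such that for all $m\geq J$ and all vertices $v$:
\begin{enumerate}
\item\label{i:index} $R_m(v)$ has index at most $m^{n^2}$ in $\G_v$;
\item\label{i:lf} $P_m(v)$ is a locally finite subgroup of $\G$; and
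\item\label{i:near} if $A\leq\G$ is $mN$--robust and the orbit $A\cdot v$ has at most $N$ points, then $\K[A]\subset\cA_m(v)$, and so $A\leq P_m(v)$.
\end{enumerate}
\end{theorem}

\noindent In particular, any finitely many $JN(r)$--robust subgroups with $d_A(v)\leq r$ at a common vertex $v$ generate a finite group. Also $\cA_m(v)$ decreases as $m$ increases.

\subsection{Vertex stabilisers}

We use the following form of Theorem~0.2 of Larsen--Pink~\cite{LP}.

\begin{theorem}\label{t:LP}
Let $\K$ be a field of characteristic $p\geq0$. Every finite group $F\leq\GL_n(\K)$ has normal subgroups $F_3\leq F_2\leq F_1$ such that $[F:F_1]$ is bounded in terms of $n$ alone, $F_1/F_2$ is a direct product of nonabelian simple groups, $F_2/F_3$ is abelian, and $F_3$ is a $p$--group. If $p=0$ then $F_3$ is trivial.
\end{theorem}

\begin{lemma}\label{l:triangular}
There is an integer $J$, depending only on $n$ and $X$, such that each $\G_v$ has a subgroup of index at most $J$ which is triangularisable, and which is abelian if $\K$ has characteristic $0$.
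\end{lemma}

\begin{proof}
The finite group $F=\G_v$ acts faithfully on the $1$--skeleton of the barycentric subdivision of $X$. This is a connected graph, of valence at most $D$ say. List its vertices as $v=v_0,v_1,\dots$, with each after the first adjacent to an earlier one. The subgroup of $F$ fixing $v$ and all neighbours of $v_0,\dots,v_{i-1}$ fixes $v_i$, so it permutes the neighbours of $v_i$. These subgroups form a subnormal series of $F$ whose quotients embed in the symmetric group on $D$ letters. Thus all composition factors of $F$ have order at most $D!$.

Apply Theorem~\ref{t:LP}. Each simple factor of $F_1/F_2$ has order at most $D!$, and this order is divisible by a prime $\ell\neq p$. If $u$ of the factors share the prime $\ell$, then $(\Z/\ell)^u$ is a quotient of an $\ell$--subgroup of $F$. Such a subgroup is conjugate to a group of monomial matrices, so it has a diagonal subgroup of index at most $n!$. It is therefore generated by $n+n!$ elements, and $u\leq n+n!$. It follows that $[F:F_2]$ is bounded in terms of $n$ and $D$.

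The normal $p$--subgroup $F_3$ acts trivially on every irreducible constituent of the $F_2$--module $\K^n$. As $F_2/F_3$ is abelian, these constituents have dimension one. So $F_2$ is the required subgroup.
\end{proof}

\subsection{Proof of Theorem~\ref{t:margulis}}

For~\eqref{i:index}, start with $\G_v$, and as long as the current group is not $m$--robust, pass to a subgroup of index at most $m$ with smaller span. The process stops after fewer than $n^2$ steps.

For~\eqref{i:lf}, take $J$ from Lemma~\ref{l:triangular}. Since $m\geq J$, the algebra $\cA_m(v)$ is spanned by the intersection of $R_m(v)$ with the subgroup given by that lemma. In characteristic $0$ the algebra is thus commutative, and $P_m(v)$ is an abelian torsion group. In characteristic $p>0$ we may assume that it consists of upper triangular matrices. An upper triangular matrix has finite order exactly when its diagonal entries are roots of unity. Such matrices form a group which is an extension of an abelian torsion group by a nilpotent group of finite exponent, and so is locally finite. Hence $P_m(v)$ is a locally finite group.

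For~\eqref{i:near}, the subgroup $A\cap\G_v$ has index at most $N$ in $A$. It therefore spans $\K[A]$ and is $m$--robust, so it lies in $R_m(v)$. \qed

\section{Proof of the Main Theorem}\label{s:proof}

Throughout this section $X$ is hyperbolic or $\CAT(0)$, and $\G$ is a nonuniform lattice in $G$ with $\G\leq\GL_n(\K)$. In the hyperbolic case we replace $X$ by the hyperbolic graph $Y$ in all metric arguments. This does not affect Theorem~\ref{t:margulis}, whose statement does not involve the metric.

In Section~\ref{ss:cuspidal} we give a criterion for a subgroup of $\G$ to belong to a cusp. In Section~\ref{ss:descent} we define descent, and show that it determines the structure of the thin part. We establish descent in the two cases of the Main Theorem in Sections~\ref{ss:hyperbolic} and~\ref{ss:rank_one}, and finish the proof in Section~\ref{ss:conclusion}.

\subsection{Cuspidal subgroups}\label{ss:cuspidal}

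For a locally finite subgroup $P\leq\G$, let $P^+$ be the group generated by the normalisers in $\G$ of all locally finite subgroups of $\G$ containing $P$. We say $P$ is \emph{cuspidal} if $P^+$ is locally finite.

Suppose $P$ is cuspidal. Then $P^+$ is its own normaliser in $\G$. Moreover, every locally finite $P'\geq P$ is cuspidal, with $P'^+=P^+$. Indeed $P'^+\leq P^+$ by definition, and $P^+\leq P'^+$ because $P^+$ is a locally finite group containing $P'$.

\begin{definition}\label{d:slim}
A geodesic from $x$ to $y$ is \emph{$E$--slim} if it lies in the closed $E$--neighbourhood of every path from $x$ to $y$ made of at most five geodesic segments.
\end{definition}

\noindent In a hyperbolic space there is an $E$ for which all geodesics are $E$--slim.

\begin{lemma}\label{l:cuspidal}
Let $P\leq\G$ be locally finite, let $x$ be a vertex and let $E>0$. Suppose there are vertices $y_k$, joined to $x$ by $E$--slim geodesics, such that the orders of the groups $B_k=P\cap\G_{y_k}$ tend to infinity. Then $P$ is cuspidal.
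\end{lemma}

\begin{proof}
We use repeatedly that only finitely many elements of $\G$ move some point of a given bounded set by at most a given distance. In particular $d(x,y_k)\to\infty$. After passing to a subsequence, the slim geodesics $\sigma_k$ from $x$ to $y_k$ converge to a geodesic ray $\rho$ with $\rho(0)=x$. This ray has the following property.
\begin{itemize}
\item[$(*)$] If $s<t<s'$, then $\rho(t)$ is within $E$ of every path from $\rho(s)$ to $\rho(s')$ made of at most three geodesic segments.
\end{itemize}
To see this, extend the path by $\rho[0,s]$ and by a geodesic $[\rho(s'),y_k]$, apply slimness to $\sigma_k(t)$, and let $k\to\infty$. If $\sigma_k(t)$ is within $E$ of one of the added segments for infinitely many $k$, then comparing distances from $x$ gives $t-s\leq E$ or $s'-t\leq E$, and $(*)$ again holds.

Let $\Lambda$ be the group of all $\gamma\in\G$ such that $\gamma\rho$ is at finite Hausdorff distance from $\rho$. Let $P'\geq P$ be locally finite. We show that the normaliser of $P'$ lies in $\Lambda$, and that $\Lambda$ is locally finite. Put $c_1=4c+2E$.

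\medskip\noindent\emph{Step 1. For every finite subgroup $F\leq P'$, we have $d_F(\rho(t))\leq c_1$ for all large $t$.}
Let $z$ be a centre for $F$ and $z_k$ a centre for the finite group $\langle F,B_k\rangle$. By (C2), $d_F\leq4c$ on $[z,z_k]$ and $d_{B_k}\leq4c$ on $[z_k,y_k]$. Since $|B_k|\to\infty$, the segments $[z_k,y_k]$ eventually miss any given bounded set. Fix $t>d(x,z)+E$, and apply slimness to the path through $x,z,z_k,y_k$. For large $k$ the point $\sigma_k(t)$ must be within $E$ of $[z,z_k]$. Hence $d_F(\rho(t))\leq c_1$.

\medskip\noindent\emph{Step 2. If $\gamma\in\G$ normalises $P'$, then $\gamma\in\Lambda$.}
Fix $t>0$, and choose a finite subgroup $F\leq P'$ so large that $d_F>3c_1+c$ on the closed $E$--ball about $\rho(t)$. By Step~1 applied to $F$ and $\gamma^{-1}F\gamma$, for large $s$ we have $d_F\leq c_1$ at both $\rho(s)$ and $\gamma\rho(s)$. By (C2), a geodesic between these points misses that ball. Applying $(*)$ to the path through $x,\gamma x,\gamma\rho(s),\rho(s)$ shows that $\rho(t)$ is within $E$ of $[x,\gamma x]\cup\gamma\rho$. So $\rho$ lies in a bounded neighbourhood of $\gamma\rho$. As both are geodesic rays, $\gamma\in\Lambda$.

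\medskip\noindent\emph{Step 3. Every $\gamma\in\Lambda$ moves $\rho(t)$ by at most $8E$ for all large $t$.}
Let $\rho'$ be a subray of a $\Lambda$--translate of $\rho$, parametrised from $0$. Then
\begin{equation}\label{e:asymptotic}
d(\rho'(t),\rho)\leq E\quad\text{whenever}\quad t>d(\rho'(0),\rho)+E.
\end{equation}
This is $(*)$ for $\rho'$, applied to the path which goes from $\rho'(0)$ to a nearest point of $\rho$, runs along $\rho$, and returns to a distant point of $\rho'$ by a segment of bounded length.

Thus for large $t$ there is $u(t)$ with $d(\gamma\rho(t),\rho(u(t)))\leq E$. The function $u(t)-t$ is bounded, and its values at $t$ and at any much larger $t'$ differ by at most $2E$. Let $\tau$ be one of its accumulation values at infinity. Then for some $t_0$,
\begin{equation}\label{e:shift}
d(\gamma\rho(t),\rho(t+\tau))\leq3E\quad\text{for all }t\geq t_0.
\end{equation}
It suffices to show $|\tau|\leq5E$. If not, then after replacing $\gamma$ by its inverse if necessary, \eqref{e:shift} holds with $\tau>5E$. Put $p=\rho(t_0)$. Iterating~\eqref{e:shift} gives $d(p,\gamma^jp)\geq j(\tau-3E)$, so the points $\gamma^jp$ go to infinity.

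We claim that $d(\gamma^jp,\rho)\leq4E$ for all $j\geq0$. If this holds for $j$, then~\eqref{e:asymptotic} shows that $\gamma^j\rho(t_0+\tau)$ is within $E$ of $\rho$. By~\eqref{e:shift} this point is within $3E$ of $\gamma^{j+1}p$, and the claim follows by induction.

By the claim and Step~1, each finite $F\leq P$ satisfies $d_F(\gamma^jp)\leq c_1+8E$ for large $j$. So $|F|$ is at most the number of elements of $\G$ which move $p$ by at most $c_1+8E$. This is impossible, since $P$ has arbitrarily large finite subgroups.

\medskip\noindent\emph{Step 4. The group $\Lambda$ is locally finite.}
Let $\Theta\subset\Lambda$ be finite and symmetric, with $1\in\Theta$, and put $N=N(8E+2c)$. By Step~3 there is a vertex $v$, near some $\rho(t)$, which every element of $\Theta^N$ moves by at most $8E+2c$. The sets $\{v\}\subset\Theta v\subset\dots\subset\Theta^Nv$ have at most $N$ elements, so two consecutive ones are equal. Thus $\langle\Theta\rangle$ has a finite orbit, and is finite.
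\end{proof}

\subsection{Descent and the thin part}\label{ss:descent}

The \emph{$M$--thin part} is the set $\{v\in V\mid h(v)>M\}$. Let $M\geq h(o)$. If $C$ is a component of the $M$--thin part, then $\partial C$ is nonempty and its vertices satisfy $M/\Delta<h\leq M$. Hence the components fall into finitely many $\G$--orbits.

\begin{definition}\label{d:descent}
The lattice $\G$ \emph{descends} if there are constants $r,E,b,m_*,M_*$, with $b\geq2$, for which the following holds. Whenever $m\geq m_*$, $M\geq M_*$ and $h(v)\geq bM$, there is a vertex $x$ such that:
\begin{enumerate}
\item $M/b\leq h(x)\leq M$;
\item $d_{R_m(x)}(v)\leq r$; and
\item some geodesic from $x$ to $v$ is $E$--slim.
\end{enumerate}
\end{definition}

\begin{proposition}\label{p:thin}
If $\G$ descends, then for all large $M$, every component of the $M$--thin part has locally finite stabiliser in $\G$.
\end{proposition}

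\begin{proof}
Put $e=n^2$. Choose $m_0\geq\max\{m_*,J\Delta\}$ and put $m_i=m_0N(r)^i$ for $0\leq i\leq e$. We first show that $P_{m_0}(v)$ is cuspidal whenever $h(v)$ is large enough.

There are finitely many $\G$--orbits of vertices of depth at most $M$. So by Lemma~\ref{l:cuspidal} there is a number $\varphi(M)$ with the following property: if $h(x)\leq M$ and $0\leq i\leq e$, and if some vertex $y$ joined to $x$ by an $E$--slim geodesic satisfies $|P_{m_i}(x)\cap\G_y|\geq\varphi(M)$, then $P_{m_i}(x)$ is cuspidal. Define $M_e=M_*$ and, for $i=e,\dots,1$,
\[
M_{i-1}=b\max\{bM_i,\ m_e^{\,e}\,\varphi(M_i)\}.
\]

Let $x_0=v$ have depth at least $M_0/b$. Applying descent $e$ times, we obtain vertices $x_1,\dots,x_e$ such that $M_i/b\leq h(x_i)\leq M_i$, the group $R_{m_i}(x_i)$ moves $x_{i-1}$ by at most $r$, and $x_i$ is joined to $x_{i-1}$ by an $E$--slim geodesic. By Theorem~\ref{t:margulis}\eqref{i:near},
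\[
\cA_{m_0}(x_0)\supset\cA_{m_1}(x_1)\supset\dots\supset\cA_{m_e}(x_e).
\]
These $e+1$ algebras have dimensions between $1$ and $e$, so $\cA_{m_{i-1}}(x_{i-1})=\cA_{m_i}(x_i)$ for some $i$. Then $P_{m_i}(x_i)\cap\G_{x_{i-1}}$ contains $R_{m_{i-1}}(x_{i-1})$, which by Theorem~\ref{t:margulis}\eqref{i:index} has order at least $h(x_{i-1})/m_e^{\,e}\geq\varphi(M_i)$. Hence $P_{m_i}(x_i)$ is cuspidal, and so is the locally finite group $P_{m_0}(v)$ which contains it.

Now let $M\geq M_0$, and let $v$ and $w$ be adjacent vertices of the $M$--thin part. Since $m_0\geq J\Delta$, Theorem~\ref{t:margulis} shows that $P_{m_0}(v)$ and $P_{m_0}(w)$ both lie in the locally finite group $P_J(w)$. Therefore
\[
P_{m_0}(v)^+=P_J(w)^+=P_{m_0}(w)^+.
\]
So the locally finite group $P_{m_0}(v)^+$ depends only on the component $C$ containing $v$. By equivariance the stabiliser of $C$ normalises this group, and hence is contained in it.
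\end{proof}

\subsection{Descent for hyperbolic complexes}\label{ss:hyperbolic}

\begin{proposition}\label{p:hyperbolic}
If $X$ is hyperbolic and $\G$ is finitely generated, then $\G$ descends.
\end{proposition}

\begin{proof}
Recall that we are working in the graph $Y$. We first check that every point of its Gromov boundary is a limit point of $\G o$. Otherwise there is a geodesic ray $\rho$ from $o$ and a constant $a$ with $(\gamma o\,|\,\rho(t))_o\leq a$ for all $\gamma\in\G$ and all integers $t\geq0$. Then $d(\rho(t),\G o)\geq t-2a$, so the vertices $\rho(t)$ lie in infinitely many orbits and their depths are unbounded. But if $\gamma$ fixes $\rho(t)$, then $d(o,\gamma o)=2(\gamma o\,|\,\rho(t))_o\leq2a$. This bounds their depths, a contradiction.

The graph $Y$ is infinite, locally finite and vertex-transitive, so every vertex lies on a bi-infinite geodesic. Approximating its ends by points of $\G o$, we find an integer $c_2$ such that every vertex is within $c_2$ of a geodesic with both endpoints in $\G o$.

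Since $\G$ is finitely generated, $\G o$ lies in a connected $\G$--invariant subgraph of $Y$ with finitely many orbits of vertices. Let $M_*$ bound the depth on this subgraph. With $L$ and $L'$ as in Lemma~\ref{l:chain}, put
\[
b=\Delta^{c_2+1},\qquad m_*=J\Delta\,N(4c+2L+2),\qquad r=4c+2L'+2c_2.
\]

Suppose $m\geq m_*$, $M\geq M_*$ and $h(v)\geq bM$. Take a geodesic with endpoints in $\G o$ which contains a vertex $v'$ within $c_2$ of $v$. Then $h(v')>M$. Let $C$ be the component of the $M$--thin part containing $v'$. Let $x'$ be the vertex of the geodesic just before it first enters $C$, and $y'$ the vertex just after it last leaves $C$. By the choice of $M_*$, the orbit $\G o$ lies in a single component of $V-C$, and this component contains $x'$ and $y'$. By Lemma~\ref{l:boundary}, $x'$ and $y'$ are joined by a path in $\partial C$. Every vertex $x$ of this path has $M/b\leq h(x)\leq M$.

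Consider the groups $R_m(x)$, for $x$ on this path. By Theorem~\ref{t:margulis}, any two consecutive ones generate a finite group. Choose a shortest sequence $B_1,\dots,B_l$ of these groups such that $B_1=R_m(x')$, $B_l=R_m(y')$ and each $\langle B_i,B_{i+1}\rangle$ is finite. By minimality, each $\langle B_i,B_{i+2}\rangle$ is infinite.

Put $p_0=x'$ and $p_l=y'$, and for $0<i<l$ let $p_i$ be a centre for $\langle B_i,B_{i+1}\rangle$. By (C2), $d_{B_i}\leq4c$ on $\sigma_i=[p_{i-1},p_i]$. If $d(\sigma_i,\sigma_{i+2})\leq L$, then $B_i$ and $B_{i+2}$ both move some vertex by at most $4c+2L+2$, so they generate a finite group by Theorem~\ref{t:margulis}. Hence $d(\sigma_i,\sigma_{i+2})>L$ for all $i$.

Since $v'$ lies on a geodesic from $p_0$ to $p_l$, Lemma~\ref{l:chain} shows that $v'$ is within $L'$ of some $\sigma_i$. Then $d_{B_i}(v)\leq r$, and $B_i=R_m(x)$ for a vertex $x$ of the required depth. All geodesics in $Y$ are $E$--slim for a fixed $E$, so $\G$ descends.
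\end{proof}

\subsection{Descent for rank one complexes}\label{ss:rank_one}

In this section $X$ is $\CAT(0)$ and contains a contracting line $\alpha$, with constant $\kappa$ as in (K1). We will build a path from a given vertex in steps. At each step there are many directions to choose from, and at most two are forbidden. This way of using contracting segments is modelled on the Schottky sets of random walk theory (see~\cite{Go}).

\begin{lemma}\label{l:directions}
Given $q\geq2$ and $D_0\geq0$, there is a constant $D$, and there are lines $\beta_1,\dots,\beta_q$ which are reparametrised $G$--translates of $\alpha$, such that the sets $H_i=\{t_{\beta_i}\geq0\}$ satisfy:
\begin{enumerate}
\item the $H_i$ are pairwise disjoint, and $d(o,H_i)>D_0$; and
\item for $i\neq j$, every geodesic from $H_i$ to $H_j$ passes within $D$ of $o$.
\end{enumerate}
\end{lemma}

\begin{proof}
Some endpoint of $\alpha$ has infinite $\G$--orbit. Otherwise a finite index subgroup $\G'$ fixes both endpoints, and so preserves the union $\R\times X'$ of the lines parallel to $\alpha$. The factor $X'$ is bounded by (K1), and the elements of finite order in $\G'$ preserve $\{0\}\times X'$. There are thus finitely many of them, contradicting the unboundedness of $h$.

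We may therefore choose translates $\beta_1,\dots,\beta_q$ of $\alpha$, or of its reverse, with distinct forward endpoints. Put $c_0=\max_i d(o,\beta_i(0))$ and let $a>c_0+\kappa+D_0$. Suppose $t_{\beta_i}(y)\geq a$ and $t_{\beta_j}(y)\geq a$. By (K1), $[o,y]$ has points within $\kappa$ of $\beta_i(a)$ and of $\beta_j(a)$. The distances of these points from $o$ are within $c_0+\kappa$ of $a$, so $d(\beta_i(a),\beta_j(a))\leq2c_0+4\kappa$. For $a$ large this forces $i=j$.

Fix such an $a$, so that the sets $\{t_{\beta_i}\geq a\}$ are pairwise disjoint, and put $H_i=\{t_{\beta_i}\geq a+\kappa\}$. Then $d(o,H_i)>D_0$. By (K1), a geodesic from $H_i$ to $H_j$ passes within $\kappa$ of $\beta_i(a)$, so we may take $D=a+c_0+\kappa$. Finally, shift the parameter of each $\beta_i$ by $a+\kappa$.
\end{proof}

\begin{proposition}\label{p:rank_one}
If $X$ is $\CAT(0)$ of rank one and $\G$ has a spectral gap, then $\G$ descends.
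\end{proposition}

\begin{proof}
\emph{Step 1. Constants.}
Let $\nu$ be a compactly supported probability measure on $G$ whose averaging operator on $L^2_0(\G\bs G)$ has norm $\lambda<1$. Choose $M_*$ so that
\begin{equation}\label{e:thick}
\mu\{\G g\mid h(go)>M_*\}<\tfrac12(1-\lambda).
\end{equation}
Apply Lemma~\ref{l:directions} with $q\geq4/(1-\lambda)$ and $D_0=\max_{s\in\supp\nu}d(o,so)$. Since $G$ is cocompact, there are $f_1,\dots,f_q\in G$ with $t_{\beta_i}(f_io)>6\kappa+D+D_0$. Put
\[
L=D_0+\max_i\big(d(o,\beta_i(0))+d(\beta_i(0),f_io)\big),\qquad r=6L+2\kappa,\qquad m_*=JN(r).
\]
Fix $m\geq m_*$. For each vertex $w$, only finitely many $m$--robust subgroups $A\leq\G$ satisfy $d_A(w)\leq r$. By Theorem~\ref{t:margulis} they generate a finite group. Choose a point $z(w)\in X$ fixed by this group.

\medskip\noindent\emph{Step 2. Chains.}
A \emph{chain} consists of vertices $w_0,\dots,w_j$ and lines $\ell_1,\dots,\ell_j$, where $j\geq0$, satisfying the following conditions for $1\leq k\leq j$. We write $t_k$ for $t_{\ell_k}$.
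\begin{itemize}
\item[(a)] There are $g\in G$, $s\in\supp\nu$ and $i$ such that $w_{k-1}=go$, $\ell_k=gs\beta_i$ and $w_k=gsf_io$.
\item[(b)] $t_k(z(w_{k-1}))<0$.
\item[(c)] If $k\geq2$, then $\{t_k\geq0\}\subset\{t_{k-1}\geq5\kappa\}$.
\end{itemize}
By (a), the point $\ell_k(0)$ is within $L$ of both $w_{k-1}$ and $w_k$, and we have $t_k(w_{k-1})<0$ and $t_k(w_k)>6\kappa+D+D_0$. Together with (c) this gives
\begin{equation}\label{e:separate}
t_k(w_0)<0\quad\text{and}\quad t_k(w_j)\geq5\kappa\qquad\text{for }1\leq k\leq j.
\end{equation}

Suppose a chain ends at $w_j=go$, and let $s\in\supp\nu$. We claim that for at least $q-2$ values of $i$, the line $gs\beta_i$ and the vertex $gsf_io$ extend the chain. The sets $gsH_i$ are disjoint, so at most one of them contains $z(w_j)$. Thus (b) excludes at most one $i$. If $j\geq1$ and two of these sets meet $\{t_j<5\kappa\}$, then by (K2) some geodesic between them lies in $\{t_j\leq6\kappa\}$. This geodesic passes within $D$ of $gso$, hence within $D+D_0$ of $w_j$, contradicting $t_j(w_j)>6\kappa+D+D_0$. So (c) also excludes at most one $i$.

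\medskip\noindent\emph{Step 3. Every vertex $v$ is the start of a chain which ends at depth at most $M_*$.}
Let $U$ be the set of cosets $\G g$ such that $go$ is the last vertex of some chain starting at $v$. This is a nonempty open subset of $\G\bs G$. Consider the operator
\[
T\phi(\G g)=\frac1q\sum_{i=1}^q\int\phi(\G gsf_i)\,d\nu(s).
\]
It is the product of the averaging operator of $\nu$ with an average of unitary operators. So it fixes the constants and has norm at most $\lambda$ on $L^2_0(\G\bs G)$. By Step~2, $T1_U\geq1-2/q$ on $U$. Hence
\[
(1-2/q)\,\mu(U)\leq\langle T1_U,1_U\rangle\leq\mu(U)^2+\lambda\mu(U).
\]
Thus $\mu(U)\geq1-\lambda-2/q\geq\frac12(1-\lambda)$, and the assertion follows from~\eqref{e:thick}.

\medskip\noindent\emph{Step 4. For any chain, the group $A=R_m(w_j)$ satisfies $d_A(w_0)\leq r$.}
We show by downward induction on $k$ that $A$ fixes a point within $L+\kappa$ of $w_k$. This is clear for $k=j$. If it holds for some $k\geq1$, then $A$ fixes a point within $3L+\kappa$ of $w_{k-1}$, so $d_A(w_{k-1})\leq r$. Since $A$ is $m$--robust it fixes $z(w_{k-1})$, and so it fixes the geodesic from $z(w_{k-1})$ to $w_j$. By (b), \eqref{e:separate} and (K1), this geodesic passes within $\kappa$ of $\ell_k(0)$, hence within $L+\kappa$ of $w_{k-1}$.

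\medskip\noindent\emph{Step 5. For any chain, the geodesic $\sigma=[w_0,w_j]$ is $(12\kappa+3L)$--slim.}
Consider a path from $w_0$ to $w_j$ made of at most five geodesic segments, and let $1\leq k\leq j$. Truncate $t_k$ to take values in $[0,5\kappa]$. By~\eqref{e:separate}, the truncated function increases by at least $\kappa$ between the endpoints of one of the segments. By (K1), that segment passes within $\kappa$ of $\ell_k[0,5\kappa]$. So every $w_k$ is within $6\kappa+L$ of every such path, and in particular of $\sigma$.

The projections of $w_0,\dots,w_j$ to $\sigma$ run from one end of $\sigma$ to the other in steps of length at most $2L$. Hence each point of $\sigma$ is within $6\kappa+2L$ of some $w_k$, and so within $12\kappa+3L$ of the given path.

\medskip
To finish, put $b=\max\{2,N(2L)\}$, and suppose $M\geq M_*$ and $h(v)\geq bM$. Take the chain from $v$ given by Step~3, and stop it at its first vertex $x$ of depth at most $M$. Then $h(x)\geq M/b$ by~\eqref{e:depth}, and Steps~4 and~5 give the other two conditions of Definition~\ref{d:descent}.
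\end{proof}

\subsection{Conclusion}\label{ss:conclusion}

Suppose, for a contradiction, that the linear nonuniform lattice $\G$ satisfies~\eqref{i:hyp} or~\eqref{i:rk1} of the Main Theorem. By Proposition~\ref{p:hyperbolic} or~\ref{p:rank_one}, $\G$ descends. Take $M\geq h(o)$ large enough for Proposition~\ref{p:thin}. If $\G$ is finitely generated, take $M$ also so large that $\G o$ lies in a connected subgraph of $Y$ on which $h\leq M$.

The $M$--thin part has finitely many orbits of components, and $h$ is unbounded. So some component $C$ has vertices of unbounded depth. Then $C$ is infinite, and its stabiliser $\Lambda\leq\G$ is infinite and locally finite.

There are finitely many $\G$--orbits of edges from the $M$--thin part to its complement. An element of $\G$ taking one such edge at $C$ to another preserves $C$. Hence $\Lambda$ has finitely many orbits on $\partial C$. The stabiliser in $\Lambda$ of a component of $\partial C$ therefore acts properly and cocompactly on that component. So this stabiliser is finitely generated, hence finite, and the component is finite. By Lemma~\ref{l:boundary},
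\begin{equation}\label{e:finite}
Z\cap\partial C\text{ is finite and nonempty, for every component $Z$ of $V-C$.}
\end{equation}

If $\G$ is finitely generated, then $\G o$ lies in a single component $Z$, which is thus $\Lambda$--invariant. The infinite group $\Lambda$ then preserves the finite set $Z\cap\partial C$. This is impossible, since vertex stabilisers are finite.

It remains to treat the case that $X$ is one-ended and $\G$ has a spectral gap. Since $C$ is infinite, \eqref{e:finite} now implies that every $Z$ is finite. So $\Lambda$ has finitely many orbits on $V-C$, which contains $\G o$. Thus $\Lambda$ has finite index in $\G$, and so $\G$ and $G$ are amenable.

As $G$ is also unimodular, it has compactly supported probability densities $\psi$ which are as nearly invariant as we like, in $L^1$, under right translation by a given compact set. Push the left translate of $\psi$ by $g$ forward to $\G\bs G$. The result is equally nearly invariant, and by~\eqref{e:depth} the measure of its support tends to $0$ as $h(go)\to\infty$. The square roots of these densities are almost invariant unit vectors which are almost orthogonal to the constants. This contradicts the spectral gap, and the Main Theorem is proved. \qed

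\subsection{Proof of Corollary~\ref{c:lc}}

The group $H$ contains a lattice, so it is unimodular. By Caprace--Cornulier--Monod--Tessera~\cite{CCMT}, a unimodular hyperbolic locally compact group has a compact normal subgroup such that the quotient is a closed subgroup of the isometry group of $\R$, or a virtually connected simple Lie group of real rank one, or a totally disconnected group. The image of the lattice in this quotient is again a finitely generated, linear, nonuniform lattice. Groups of the first kind have no nonuniform lattices. A group of the third kind acts with compact kernel on a Cayley--Abels graph, which is locally finite and hyperbolic, and its image is a closed vertex-transitive group of automorphisms. This is excluded by the Main Theorem. \qed

\section{Proof of Theorem~\ref{t:covolumes}}\label{s:covolumes}

\subsection{The lower bound}

We show that there is a constant $M$, depending only on $n$, $X$ and $G$, such that every lattice $\G<G$ which embeds in some $\GL_n(\K)$ has a vertex of depth at most $M$. Its covolume is then at least $1/M$.

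Let $(Q,\varepsilon)$ be a Kazhdan pair for $G$, with $Q$ compact. Choose $r$ with $d(o,so)\leq r$ for all $s\in Q$, and put $m_j=JN(r)^j$ and $\eta=\varepsilon^2/5$. The numbers
\[
\int_{\G\bs G}\dim\cA_{m_j}(go)\,d\mu(\G g)
\]
are nonincreasing in $j$ and lie in $[1,n^2]$. So for some $j\leq n^2/\eta$, the set
\[
B=\{\G g\mid\cA_{m_j}(go)\neq\cA_{m_{j+1}}(go)\}
\]
has measure at most $\eta$. Put $m=m_j$. If $s\in Q$ and neither $\G g$ nor $\G gs$ is in $B$, then Theorem~\ref{t:margulis}\eqref{i:near} gives
\[
\cA_m(go)=\cA_{m_{j+1}}(go)\subset\cA_m(gso),
\]
and likewise the reverse inclusion.

Let $\Omega=\{\cA_m(v)\mid v\in V\}$, on which $\G$ acts by conjugation. Consider the representation of $G$ induced from $\ell^2(\Omega)$. It consists of the $\G$--equivariant maps $G\to\ell^2(\Omega)$ which are square integrable on $\G\bs G$. The map $f$ sending $g$ to the characteristic function of $\{\cA_m(go)\}$ is a unit vector, and by the previous paragraph $\|sf-f\|^2\leq4\eta<\varepsilon^2$ for all $s\in Q$. So there is a nonzero $G$--invariant vector. This means that $\G$ has a finite orbit in $\Omega$.

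Hence for some vertex $v$, the locally finite group $P=P_m(v)$ is normalised by a finite index subgroup $\G'$ of $\G$. The map $\G'g\mapsto g^{-1}Pg$ then defines a conjugation-invariant probability measure on the closed amenable subgroups of $G$. By Bader--Duchesne--L\'ecureux~\cite{BDL}, any such measure is concentrated on subgroups of the amenable radical, which here is trivial. Thus $R_m(v)\leq P$ is trivial, and $h(v)\leq m^{n^2}$. Since $j\leq n^2/\eta$, this is the required bound.

\subsection{Discreteness}

Now let $X$ be hyperbolic or of rank one. Suppose that lattices $\G_i<G$ embed in $\GL_n(\K_i)$ and have pairwise distinct covolumes, all at most $t$. After conjugating, we may assume $|(\G_i)_o|\leq M$ for all $i$. Fix a nonprincipal ultrafilter $\omega$, and let $\widetilde\G$ be the subgroup of the ultraproduct $\prod_\omega\G_i$ represented by sequences $(\gamma_i)$ with $d(o,\gamma_io)$ bounded. It embeds in $\GL_n$ of the field $\prod_\omega\K_i$, and taking $\omega$--limits gives a homomorphism $\widetilde\G\to G$.

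The stabiliser of a vertex $v$ in $\widetilde\G$ is $\prod_\omega(\G_i)_v$. By~\eqref{e:depth} this group is finite, and its order is $|(\G_i)_v|$ for $\omega$--almost all $i$. Two vertices are in the same $\widetilde\G$--orbit if and only if they are in the same $\G_i$--orbit for $\omega$--almost all $i$. It follows that $\sum_{v\in\widetilde\G\bs V}1/|\widetilde\G_v|\leq t$. So $\widetilde\G\to G$ has finite kernel, and its image is a linear lattice. By the Main Theorem this lattice is uniform.

Let $F$ be a finite set of representatives for $\widetilde\G\bs V$. For $\omega$--almost all $i$, the vertices of $F$ are pairwise inequivalent under $\G_i$, and each of their neighbours in $Y$ is $\G_i$--equivalent to a vertex of $F$. Since $Y$ is connected, $F$ is then a set of representatives for $\G_i\bs V$. So $\omega$--almost all $\G_i$ have covolume $\sum_{v\in F}1/|\widetilde\G_v|$, a contradiction. \qed

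\section{Examples}\label{s:examples}

We describe some families of complexes covered by our results, and then discuss the hypotheses.

\subsection{Davis complexes and buildings}

We first prove Corollary~\ref{c:buildings}. The Davis realisation $X$ of a building of type $(W,S)$ is $\CAT(0)$, its apartments are copies of the Davis complex $\Sigma$, and it is hyperbolic if $W$ is word hyperbolic (see~\cite{D}). The first assertion of the corollary is thus case~\eqref{i:hyp} of the Main Theorem. Note that $W$ is infinite, since $G$ has a nonuniform lattice. For the second assertion, it suffices to show that $X$ has rank one when $W$ is irreducible, infinite and not affine.

By Caprace--Fujiwara~\cite{CF}, such a $W$ contains a rank one isometry of $\Sigma$. Its axis $\alpha$ is contracting in $\Sigma$ by Bestvina--Fujiwara~\cite{BF}. By Charney--Sultan~\cite{ChS}, a line in a $\CAT(0)$ space is contracting if and only if its lower divergence is superlinear. Here the lower divergence at $r$ is the infimum, over all $t$, of the lengths of paths from $\alpha(t-r)$ to $\alpha(t+r)$ which avoid the open $r$--ball about $\alpha(t)$.

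Regard $\Sigma$ as an apartment of $X$. The retraction of $X$ onto $\Sigma$ centred at a chamber containing $\alpha(t)$ is $1$--Lipschitz and preserves distances from $\alpha(t)$. Hence $\alpha$ has the same lower divergence in $X$ as in $\Sigma$, and it is contracting in $X$. \qed

\medskip
In particular, case~\eqref{i:hyp} applies to all Fuchsian buildings with cocompact automorphism group, and to the hyperbolic Platonic polygonal complexes considered in~\cite{Th}. For these complexes every linear nonuniform lattice is infinitely generated.

\subsection{Kac--Moody buildings}\label{ss:KM}

A Borel subgroup of a Kac--Moody group over a large enough finite field is a nonuniform lattice for the building of opposite sign (Carbone--Garland~\cite{CG}, R\'emy~\cite{Re1}). If all the exponents $m_{st}$ of the Weyl group are finite and the field is large enough, then the completed Kac--Moody group $G$ has Property~(T) (Dymara--Januszkiewicz~\cite{DJ}). Taking the Weyl group to be the $(3,3,4)$ triangle group shows that the hypotheses of both cases of the Main Theorem can be satisfied. For every such $G$ of irreducible, nonspherical, nonaffine type, the Main Theorem says that none of its nonuniform lattices is linear, however they are constructed.

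\subsection{Cube complexes}

By Caprace--Sageev~\cite{CS}, an unbounded, irreducible, locally finite $\CAT(0)$ cube complex with an essential cocompact group action has a contracting isometry. Case~\eqref{i:rk1} therefore applies to all of these complexes.

\subsection{The hypotheses}

The lattice $\PGL_3(\F_q[t])$ is linear and nonuniform and has Property~(T). So some hypothesis excluding affine buildings is needed. The tree lattice $\PGL_2(\F_q[t])$ is linear and nonuniform, and has a spectral gap (see~\cite{BeL}). So finite generation cannot be omitted in case~\eqref{i:hyp}, and one of the two alternatives is needed in case~\eqref{i:rk1}.

Two questions remain open. We do not know whether a rank one complex which is not hyperbolic can have a finitely generated, linear, nonuniform lattice. We also do not know whether a one-ended hyperbolic complex can have an infinitely generated linear lattice. For $\CAT(0)$ complexes, the Main Theorem shows that a lattice of either kind would have no spectral gap.

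\begin{thebibliography}{99}

\bibitem{ACT} G. Arzhantseva, C. Cashen and J. Tao, \emph{Growth tight actions}, Pacific J. Math. 278 (2015).

\bibitem{BCL} U. Bader, P.-E. Caprace and J. L\'ecureux, \emph{On the linearity of lattices in affine buildings and ergodicity of the singular Cartan flow}, J. Amer. Math. Soc. 32 (2019).

\bibitem{BDL} U. Bader, B. Duchesne and J. L\'ecureux, \emph{Amenable invariant random subgroups}, Israel J. Math. 213 (2016).

\bibitem{BFS} U. Bader, A. Furman and R. Sauer, \emph{Lattice envelopes}, Duke Math. J. 169 (2020).

\bibitem{BL} H. Bass and A. Lubotzky, \emph{Tree lattices}, Progr. Math. 176, Birkh\"auser, 2001.

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem{BeL} B. Bekka and A. Lubotzky, \emph{Lattices with and lattices without spectral gap}, Groups Geom. Dyn. 5 (2011).

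\bibitem{BF} M. Bestvina and K. Fujiwara, \emph{A characterization of higher rank symmetric spaces via bounded cohomology}, Geom. Funct. Anal. 19 (2009).

\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CCMT} P.-E. Caprace, Y. Cornulier, N. Monod and R. Tessera, \emph{Amenable hyperbolic groups}, J. Eur. Math. Soc. 17 (2015).

\bibitem{CF} P.-E. Caprace and K. Fujiwara, \emph{Rank-one isometries of buildings and quasi-morphisms of Kac--Moody groups}, Geom. Funct. Anal. 19 (2010).

\bibitem{CLB} P.-E. Caprace and A. Le Boudec, \emph{Bounding the covolume of lattices in products}, Compos. Math. 155 (2019).

\bibitem{CM} P.-E. Caprace and N. Monod, \emph{Isometry groups of non-positively curved spaces: discrete subgroups}, J. Topol. 2 (2009).

\bibitem{CS} P.-E. Caprace and M. Sageev, \emph{Rank rigidity for CAT(0) cube complexes}, Geom. Funct. Anal. 21 (2011).

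\bibitem{CG} L. Carbone and H. Garland, \emph{Existence of lattices in Kac--Moody groups over finite fields}, Commun. Contemp. Math. 5 (2003).

\bibitem{ChS} R. Charney and H. Sultan, \emph{Contracting boundaries of CAT(0) spaces}, J. Topol. 8 (2015).

\bibitem{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem{D} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{DJ} J. Dymara and T. Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. 150 (2002).

\bibitem{FHT} B. Farb, G. C. Hruska and A. Thomas, \emph{Problems on automorphism groups of nonpositively curved polyhedral complexes and their lattices}, in Geometry, rigidity, and group actions, University of Chicago Press, 2011.

\bibitem{Go} S. Gou\"ezel, \emph{Exponential bounds for random walks on hyperbolic spaces without moment conditions}, Tunis. J. Math. 4 (2022).

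\bibitem{LP} M. J. Larsen and R. Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. 24 (2011).

\bibitem{Lu} A. Lubotzky, \emph{Lattices in rank one Lie groups over local fields}, Geom. Funct. Anal. 1 (1991).

\bibitem{Mo} N. Monod, \emph{Arithmeticity vs.\ nonlinearity for irreducible lattices}, Geom. Dedicata 112 (2005).

\bibitem{Ra} M. S. Raghunathan, \emph{Discrete subgroups of algebraic groups over local fields of positive characteristics}, Proc. Indian Acad. Sci. Math. Sci. 99 (1989).

\bibitem{Re1} B. R\'emy, \emph{Construction de r\'eseaux en th\'eorie de Kac--Moody}, C. R. Acad. Sci. Paris S\'er. I Math. 329 (1999).

\bibitem{Re2} B. R\'emy, \emph{Topological simplicity, commensurator super-rigidity and non-linearities of Kac--Moody groups}, with an appendix by P. Bonvin, Geom. Funct. Anal. 14 (2004).

\bibitem{RR} B. R\'emy and M. Ronan, \emph{Topological groups of Kac--Moody type, right-angled twinnings and their lattices}, Comment. Math. Helv. 81 (2006).

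\bibitem{Th} A. Thomas, \emph{Existence, covolumes and infinite generation of lattices for Davis complexes}, Groups Geom. Dyn. 6 (2012); arXiv:0807.3312.

\bibitem{TW} A. Thomas and K. Wortman, \emph{Infinite generation of non-cocompact lattices on right-angled buildings}, Algebr. Geom. Topol. 11 (2011).

\end{thebibliography}

\end{document}
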